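\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}

\begin{document}
\title{Linear-Time Full-Amplitude Simulation of Low-Cut Quantum Circuits on Distributed Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A full-amplitude simulator returns $2^n$ numbers, but standard implementations spend $\Theta(2^n)$ operations on every gate. We prove that $O(2^n)$ operations suffice for an entire circuit applied to $|0\cdots0\rangle$, provided that it has polynomial size and that the gates crossing some balanced cut are at most $(1/4-\epsilon)n$ CNOT gates. This class includes hardware-efficient ansatz circuits of linear depth. The simulation is exact, its cost is optimal up to a constant factor, and it can be distributed without exchanging amplitudes. The underlying result is that, for every $\alpha<1/2$, an $N\times N^\alpha$ matrix can be multiplied by an $N^\alpha\times N$ matrix with $O(N^2)$ operations, additions included. Earlier bounds lost a polylogarithmic or $N^{o(1)}$ factor, or counted multiplications only. The threshold $1/2$ cannot be raised. The results are asymptotic, and no implementation is reported.
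\end{abstract}

\noindent\textbf{Keywords:} Quantum Circuit Simulation, Circuit Cutting, Rectangular Matrix Multiplication, Parallel Algorithms

\section{Introduction}

Variational algorithms for chemistry and optimization are largely designed and debugged on classical computers. A full-amplitude simulator is the reference tool for this work, because it returns the exact state of all $n$ qubits. Its cost cannot fall below the $2^n$ steps needed to write that state. A natural measure of its efficiency is therefore the number of operations per amplitude.

Zhong, Fan and Li \cite{ZFL} accelerate such a simulator by pipelining communication, staggering gates on GPUs and fusing adjacent gates. They report a $4.52\times$ CPU speedup for a 30-qubit hardware-efficient ansatz (HEA). Other systems reduce communication by reordering qubits \cite{HS,Atlas}. A different approach cuts the circuit in two, simulates the halves and merges the results by a matrix product \cite{Markov,Herzog,Matsumoto}. These methods face three obstacles. (1) Fusion into gates of bounded size leaves $\Theta(nd)$ operations per amplitude for an HEA with $d$ layers. (2) Alman's optimal Walsh--Hadamard circuits \cite{Alman} lower this to $O(d\sqrt n)$, but applying even one layer of Hadamard gates to an arbitrary vector requires $\Omega(\sqrt n)$ linear operations per amplitude \cite{OpenAI}. (3) No known merge algorithm takes linear time. Coppersmith's algorithm multiplies $N\times N^\alpha$ by $N^\alpha\times N$ matrices in $N^2\operatorname{polylog}N$ operations for $\alpha\le0.172$ \cite{Cop82,Williams}. Recent work gives $N^{2+o(1)}$ for $\alpha<1/2$ \cite{Uznanski,ABZ}. The result closest to ours is due to Lee \cite{Lee}, who obtains $O(N^2)$ in Coppersmith's range when only the bilinear multiplications are counted.

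We remove the third obstacle, and thereby avoid the first two. The solution has three parts:
\begin{enumerate}
\item \textbf{Erasure-Coded Expansion (ECE):} a Kronecker power is applied in linear time to any vector supported on suitably atypical indices. A sparse parity structure halves the size of the problem in each round.
\item \textbf{Cross-Tile Aggregation (CTA):} many tiles of a very thin product are computed together, so that every correction term has the form required by ECE.
\item \textbf{Sparse and Low-Rank Splitting (SLS):} the decoding map of a fast multiplication algorithm is divided into parts that CTA and ECE can process. This extends the linear bound to every $\alpha<1/2$.
\end{enumerate}

The main statements are Theorems~\ref{thm:mm} and~\ref{thm:sim}, and Table~\ref{tab} compares the resulting costs. The proof is self-contained for $\alpha\le0.09$. The full range uses two cited theorems, which are stated in Section~\ref{sec:merge}.

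\begin{table}[ht]
\centering
\caption{Cost of computing all amplitudes of an $n$-qubit HEA with $d$ layers}\label{tab}
\begin{tabular}{lll}
\toprule
Method & Operations per amplitude & Range\\
\midrule
Gate by gate, with fusion \cite{ZFL} & $\Theta(nd)$ & any $d$\\
Layer by layer, using \cite{Alman} & $O(d\sqrt n)$ & any $d$\\
Cutting, ordinary matrix product & $O(2^d)$ & any $d$\\
Cutting, using \cite{Cop82,Williams} & $\operatorname{poly}(d)$ & $d\le0.085n$\\
Cutting, using \cite{Uznanski,ABZ} & $2^{o(n)}$ & $d\le(1/4-\epsilon)n$\\
This work & $O(1)$ & $d\le(1/4-\epsilon)n$\\
\bottomrule
\end{tabular}
\end{table}

\section{Full-amplitude Simulation by Cutting}

\subsection{Linear Algebra of a Cut Circuit}

Consider a circuit of $G\ge1$ one- and two-qubit gates applied to $|0\cdots0\rangle$, and divide the qubits into sets $A$ and $B$. A gate that crosses the cut is a sum of $\rho$ products $U_j\otimes V_j$. One can take $\rho=2$ for a controlled gate or a $ZZ$ rotation, and $\rho\le4$ in general. Consecutive crossing gates may also be cut jointly \cite{Herzog}. If all of them are controlled by qubits from a set of $b$ qubits on one side, fixing these qubits writes the whole block as a sum of $\rho=2^b$ products.

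The \emph{cut cost} $c$ is the sum of $\log_2\rho$ over all crossing gates or blocks. Expanding them gives
\begin{equation}\label{eq:cut}
|\psi\rangle=\sum_{j=1}^{2^c}|u_j\rangle_A|v_j\rangle_B,
\qquad\text{that is,}\qquad \Psi=XY.
\end{equation}
Here $\Psi$ is the statevector arranged as a $2^{|A|}\times2^{|B|}$ matrix. The columns of $X$ are the $u_j$, and the rows of $Y$ are the $v_j$. Gate-by-gate simulation produces each $u_j$ in $O(G2^{|A|})$ operations and each $v_j$ in $O(G2^{|B|})$.

\subsection{Operation Counts}

An operation is an exact addition or multiplication of complex numbers, and fixed constants may be used. Addressing and setup are treated in Section~\ref{sec:merge}. We write $[k]=\{1,\dots,k\}$.

All our matrix algorithms are \emph{bilinear}. They compute linear forms in $X$ and in $Y$, multiply these in pairs, and apply a fixed \emph{decoding matrix} to the products. Such an algorithm remains valid when the entries are replaced by blocks. Its $L$th tensor power multiplies matrices whose dimensions are raised to the power $L$, and it has the $L$th Kronecker power as its decoding matrix.

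We also use Yates's method \cite{Yates}, which applies a Kronecker product one factor at a time. For $L$ factors of bounded size, its cost is $O(L)$ times the size of the largest intermediate array.

\section{Design of a Linear-Time Merge}

\subsection{Basic Framework of the Distributed Simulation}

Let $m$ global qubits specify the rank of one of $2^m$ processes, and let the other $l=n-m$ qubits be local. Each process then owns a rectangular block of $\Psi$, which it computes by Algorithm~\ref{alg}. The rest of this section makes the last step linear in the size of the block.

\begin{algorithm}[ht]
\caption{Simulation on One Process}\label{alg}
\begin{algorithmic}[1]
\Require Circuit, cut $A|B$, rank of the process
\Ensure The $2^l$ local amplitudes
\State Compute the factors $X$ and $Y$ of Equation~\eqref{eq:cut}
\State Keep the rows of $X$ and columns of $Y$ whose global bits match the rank
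\State Multiply the remaining matrices
\end{algorithmic}
\end{algorithm}

\subsection{Erasure-Coded Expansion}

Fix $0<\delta\le1$, integers $q,r$ with $1\le r\le\delta q/128$, and a $q\times q$ matrix $F$. Call the letters $1,\dots,r$ \emph{marked}. Let $\Omega(k,s)$ be the set of words in $[q]^k$ with at least $s$ marked letters. We want to apply $F^{\otimes L}$ to a vector supported on $\Omega(L,\delta L)$ without the factor $L$ of Yates's method.

If every word in the support had a marked letter in a small fixed set of positions, we could split off that letter and recurse on a much smaller array. No such set exists. We therefore give different slices of the array different sets, and treat the few slices that miss all marks of a word as erasures. The parity structure comes from the standard expansion argument for sparse codes \cite{SS}.

\begin{lemma}\label{lem:code}
Let $t=\lceil30/\delta\rceil$, $k\ge1$ and $J\ge10^5k$. There are sets $I_1,\dots,I_J\subseteq[k]$ of size at most $t$, and a $J\times\lfloor J/4\rfloor$ integer matrix $\Gamma$ with at most four nonzero entries per row, with the following property. For every $T\subseteq[k]$ with $|T|\ge\delta k/2$, the rows $j$ of $\Gamma$ with $I_j\cap T=\emptyset$ are linearly independent.
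\end{lemma}

\begin{proof}
Form each $I_j$ from $t$ independent uniform samples. It misses a given $T$ with probability at most $e^{-15}$. Put $a_0=\lceil10^{-5}J\rceil\ge k$. The probability that some $T$ is missed by at least $a_0$ sets is at most
\[
2^k\binom J{a_0}e^{-15a_0}\le(2\cdot10^5e^{-14})^{a_0}<1/4.
\]

Let each row of $\Gamma$ be a sum of four independent uniformly chosen coordinate vectors. In a minimal dependent set of $a$ rows, no column is chosen exactly once. Hence at least $2a$ of the $4a$ choices repeat an earlier choice. There are at least $J/5$ columns, so each choice is a repetition with conditional probability at most $20a/J$. A dependent set of at most $10^{-5}J$ rows thus exists with probability at most
\[
\sum_{1\le a\le10^{-5}J}\binom Ja2^{4a}\Big(\frac{20a}J\Big)^{2a}
\le\sum_{1\le a\le10^{-5}J}\Big(\frac{6400\,ea}J\Big)^a
\le\sum_{a\ge1}0.18^a<1/4.
\]
With probability greater than $1/2$, neither failure occurs.
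\end{proof}

\begin{lemma}[ECE]\label{lem:ece}
The matrix $F^{\otimes L}$ can be applied to a vector supported on $\Omega(L,\delta L)$ with $O(q^L)$ operations. The constant depends only on $q$ and $\delta$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Let $J=q^b$ be the least power of $q$ that is at least $10^5L$. A \emph{task} $(k,s)$ asks for $F^{\otimes k}g$, where $g$ is supported on $\Omega(k,s)$. Its \emph{volume} is $q^k$.

We start from $(L,\lceil\delta L\rceil)$ and run $\lceil\log_2L\rceil$ rounds. Each round lowers $k$ and $s$ by the same amount, which is at most $b+1=O(\log L)$. In every round the numbers $k'=k-b$ and $s'=s-b$ therefore satisfy $\delta L/2\le s'\le k'\le L$. It follows that
\begin{equation}\label{eq:omega}
|\Omega(k',s')|\le\binom{k'}{s'}\Big(\frac rq\Big)^{s'}q^{k'}
\le\Big(\frac{2e}{128}\Big)^{s'}q^{k'}\le16^{-s'}q^{k'}.
\end{equation}
Take $I_j$ and $\Gamma$ from Lemma~\ref{lem:code} for length $k'$. A round treats each task as follows.
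\begin{enumerate}
\item Apply $F^{\otimes b}$ to the first $b$ coordinates. This gives slices $g_1,\dots,g_J$ supported on $\Omega(k',s')$. It remains to compute each $F^{\otimes k'}g_j$.

\item For $y\in\Omega(k',s')$, let $T(y)$ be its set of marked positions. By Lemma~\ref{lem:code}, we can choose a vector $h(y)$ such that
\[
e_j(y):=g_j(y)-(\Gamma h(y))_j
\]
vanishes whenever $I_j\cap T(y)=\emptyset$. The vector $h(y)$ is a fixed linear function of $(g_j(y))_j$.

\item For each $j$, assign every word $y$ with $I_j\cap T(y)\ne\emptyset$ to the pair $(i,\lambda)$, where $i=\min(I_j\cap T(y))$ and $\lambda=y_i$. Let $e_{j,i,\lambda}$ be the part of $e_j$ assigned to this pair, with coordinate $i$ deleted. It is supported on $\Omega(k'-1,s'-1)$.

\item Transform the components $h_\mu$ of $h$ and the vectors $e_{j,i,\lambda}$ as new tasks. Then assemble
\[
(F^{\otimes k'}g_j)(x)=\sum_\mu\Gamma_{j\mu}(F^{\otimes k'}h_\mu)(x)
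+\sum_{i\in I_j}\sum_{\lambda=1}^rF_{x_i\lambda}\,
(F^{\otimes(k'-1)}e_{j,i,\lambda})(x_{-i}),
\]
where $x_{-i}$ is $x$ with coordinate $i$ deleted.
\end{enumerate}

Steps 1--3 cost $O(J^2)$ operations per word of $\Omega(k',s')$. By \eqref{eq:omega} and $J=O(L)$, this is $O(q^k)$ in total. The assembly sums at most $4+tr$ terms per entry, so it also costs $O(q^k)$. Since $t\le31/\delta$, the new tasks have total volume at most
\[
\frac J4q^{k'}+Jtr\,q^{k'-1}\le\Big(\frac14+\frac{31}{128}\Big)q^k<\frac{q^k}2.
\]
The costs of the rounds thus form a geometric series. The tasks left at the end have total volume at most $q^L/L$, and Yates's method completes them in $O(q^L)$ operations.
\end{proof}

\subsection{Cross-Tile Aggregation}

In this subsection $q=2^{10}$, $r=1$ and $\delta=1/8$. Let $F$ be a Hadamard matrix whose first column consists of ones. The \emph{spectrum} of a function $f$ on $[q]^L$ is $(F^{-1})^{\otimes L}f$. If $f$ does not depend on the coordinates in $T$, its spectrum is supported on words with the letter $1$ throughout $T$. It is then obtained by transforming a table of only $q^{L-|T|}$ values.

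For every integer $a\ge1$ there are $2^a$ subsets of $[16a]$ with
\begin{equation}\label{eq:sets}
|S|=8a,\qquad |S\setminus S'|\ge2a\quad(S\ne S').
\end{equation}
To find them, greedily choose binary words of length $8a$ at mutual distance at least $2a$. Each choice excludes at most $2^{8aH(1/4)}\le2^{7a}$ words, where $H$ is the binary entropy. Then let bit $i$ of a word select one element of $\{2i-1,2i\}$.

Let $S_w$ range over these sets. An \emph{aggregate} is a function $\sum_wu_wv_w$ on $[q]^{16a}$, where $u_w$ depends only on the coordinates in $S_w$, and $v_w$ only on the others. Both factors are given as tables. Each summand is an outer product, with its own division of the coordinates into rows and columns. The identity below follows Pan's aggregation technique \cite{Pan}, and complementary coordinate sets appear in the constructions of Cohn, Kleinberg, Szegedy and Umans \cite{CKSU}.

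\begin{lemma}\label{lem:agg}
All values of an aggregate can be computed with $O(q^{16a})$ operations.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:agg}
\sum_wu_wv_w=\Big(\sum_wu_w\Big)\Big(\sum_wv_w\Big)-\sum_{w\ne w'}u_wv_{w'}.
\end{equation}
The product $u_wv_{w'}$ does not depend on the coordinates in $S_{w'}\setminus S_w$. Each of the three sums on the right therefore has at most $4^a$ terms, and each term ignores at least $2a$ coordinates. Forming their tables, transforming them and adding the spectra costs $O(a4^aq^{14a})=O(q^{16a})$. The three spectra are supported on $\Omega(16a,2a)$, so Lemma~\ref{lem:ece} evaluates the three sums. One multiplication and one subtraction per entry finish the computation.
\end{proof}

The outer products that make up one tile of a matrix product all have the same rows and columns, so they do not form an aggregate. We move them to different tiles and cancel them there. This follows the idea of Uhlig's mass production \cite{Uhlig} and of batch codes \cite{IKOS}.

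\begin{proposition}[CTA]\label{prop:thin}
If $N\ge K^{2^{15}}$, an $N\times K$ matrix can be multiplied by a $K\times N$ matrix with $O(N^2)$ operations. The constant is absolute.
\end{proposition}

\begin{proof}
The case $K=1$ is immediate. Otherwise put $a=\lceil\log_2K\rceil$ and pad the inner dimension to $2^a\le K^2$. Let $W=[q]^{16a}$ and $a'=160a$, so that $|W|=2^{a'}$. We compute $|W|$ tiles of side $q^{8a'}$ together. They fill a square of side $2^{12880a}\le N$, and such squares cover the output with at most a fourfold loss.

Use \eqref{eq:sets} twice. Choose a set $S_j\subseteq[16a]$ for each inner index $j$, and a set $S'_w\subseteq[16a']$ for each tile $w\in W$. Index the rows of tile $w$ by the coordinates in $S'_w$ and its columns by the other coordinates. The tile is then a function
\[
Z_w=\sum_{j=1}^{2^a}\Theta_{w,j}\qquad\text{on }[q]^{16a'},
\]
where $\Theta_{w,j}$ is the outer product belonging to $j$. Any linear combination of the $\Theta_{w,j}$ that uses at most one $j$ for each $w$ is an aggregate.

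Let $\Delta=\Delta(w,w')$ be the set of positions where $w,w'\in W$ differ, and define
\[
\kappa_j(w,w')=\mathbf 1[\Delta\subseteq S_j]\prod_{i=1}^{6a}\Big(1-\frac{|\Delta|}i\Big).
\]
This kernel has three properties.
\begin{enumerate}
\item $\kappa_j(w,w)=1$.
\item For $w\ne w'$, at most one $j$ has $\kappa_j(w,w')\ne0$. Indeed, this requires $\Delta\subseteq S_j$ and $|\Delta|>6a$, while two of the sets $S_j$ share at most $6a$ elements.
\item The spectrum $\widehat\kappa_j(w,\cdot)$ of $w'\mapsto\kappa_j(w,w')$ is supported on $\Omega(16a,2a)$. Indeed, the indicator involves only coordinates outside $S_j$. Where it is nonzero, the other factor is a polynomial of degree $6a$ in the $8a$ variables $\mathbf 1[w_i\ne w'_i]$, $i\in S_j$. Every monomial thus ignores at least $2a$ coordinates.
\end{enumerate}
The first two properties give
\[
P_{w'}:=\sum_{w,j}\kappa_j(w,w')\Theta_{w,j}=Z_{w'}+E_{w'},
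\]
where $E_{w'}$ collects the terms with $w\ne w'$ and is a single aggregate. We compute all $|W|$ of these aggregates by Lemma~\ref{lem:agg}.

By the third property, the spectrum of $w'\mapsto P_{w'}$ is supported on $\Omega(16a,2a)$. Its value at $y$ is
\[
\sum_j\Big(\sum_w\widehat\kappa_j(w,y)\Theta_{w,j}\Big),
\]
a sum of $2^a$ aggregates. Since $|\Omega(16a,2a)|\le(8e/q)^{2a}|W|\le2^{-a}|W|$, the whole spectrum requires at most $|W|$ further aggregates. For each point of $[q]^{16a'}$, Lemma~\ref{lem:ece} then recovers all $P_{w'}$ in $O(|W|)$ operations.

Finally $Z_{w'}=P_{w'}-E_{w'}$. The total cost is $O(|W|q^{16a'})$, which is linear in the number of outputs.
\end{proof}

\subsection{Sparse and Low-Rank Splitting}

To enlarge the inner dimension, we start from a fixed algorithm with a nearly sparse decoder. Let $0<\sigma<1$. An \emph{$(\alpha_1,\sigma)$-seed} is a bilinear algorithm for $M\times K$ by $K\times M$ multiplication, with $M^{\alpha_1}\le K\le M$, that satisfies the following conditions. Write $Q=M^2$ and let $R$ be the number of products.
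\begin{enumerate}
\item[(S1)] $Q^\sigma\ge2$ and $Q\le R\le Q^{1+\sigma}$.
\item[(S2)] The $Q\times R$ decoding matrix is $D=D_0+D_1$, and each row of $D_0$ has at most $Q^\sigma$ nonzero entries.
\item[(S3)] For some integer $r\ge1$, we have $\operatorname{rank}D_1\le r\le\sigma Q/128$ and $r^\sigma R^{1-\sigma}\le Q/4$.
\end{enumerate}
Alman and Vassilevska Williams \cite{AVW} also exploit sparsity inside the tensor power of a thin-product algorithm, in order to compute selected entries. Here we need all entries.

\begin{proposition}[SLS]\label{prop:amp}
Suppose that $(\alpha_1,\sigma)$-seeds exist for every $0<\sigma<1$. Then for each $0<\alpha<\alpha_1$, a product with outer dimensions $N$ and inner dimension at most $N^\alpha$ takes $O(N^2)$ operations.
\end{proposition}

\begin{proof}
Fix a seed with $\alpha(1+2^{18}\sigma)<\alpha_1$. For large $L$, put
\[
s=\lceil\sigma L\rceil,\qquad \nu=\lceil Q^{2^{17}\sigma L}\rceil,\qquad N_L=M^L\nu.
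\]
We multiply an $N_L\times K^L$ matrix by a $K^L\times N_L$ matrix. Regard the first as an $M^L\times K^L$ array of columns of length $\nu$, and the second as an array of rows of length $\nu$.

The $L$th power of the seed expresses the answer as $D^{\otimes L}\pi$. Each entry $\pi_z$, $z\in[R]^L$, is a $\nu\times\nu$ outer product. We compute only the two vector factors of each $\pi_z$, at cost $O(LR^L\nu)=O(Q^L\nu^2)$. After one factor of each term is scaled, Proposition~\ref{prop:thin} gives:
\begin{equation}\label{eq:cheap}
\text{a linear combination of at most $Q^{4\sigma L}$ of the $\pi_z$ costs $O(\nu^2)$.}
\end{equation}
Expand $D^{\otimes L}=\sum_{T\subseteq[L]}D_T$, where $D_T$ has the factor $D_1$ at the positions in $T$ and $D_0$ elsewhere.

\emph{Terms with $|T|<s$.} Each row of their sum has at most $2^LR^{\sigma L}Q^{\sigma L}\le Q^{4\sigma L}$ nonzero entries. By \eqref{eq:cheap}, all $Q^L$ rows cost $O(Q^L\nu^2)$.

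\emph{Terms with $|T|\ge s$.} Choose an invertible $Q\times Q$ matrix $F$ whose first $r$ columns span a space containing the range of $D_1$. Only the first $r$ rows of $F^{-1}D_1$ can be nonzero. The terms therefore sum to $F^{\otimes L}g$, where
\[
g=\sum_{|T|\ge s}(F^{-1})^{\otimes L}D_T\pi
\]
is supported on $\Omega(L,s)$.

To compute the term belonging to $T$, first apply the top $r$ rows of $F^{-1}D_1$ at $s$ positions of $T$ simultaneously. This produces $r^sR^{L-s}$ blocks. Each is a combination of $R^s\le Q^{4\sigma L}$ of the $\pi_z$, so \eqref{eq:cheap} applies. Then apply the remaining factors by Yates's method. They do not enlarge the array, because $Q\le R$. By (S3), the cost over all $T$ is
\[
O\big(2^LL\,r^sR^{L-s}\nu^2\big)
=O\big(2^LL\,(r^\sigma R^{1-\sigma})^L\nu^2\big)
=O\big(L2^{-L}Q^L\nu^2\big).
\]
Now use Lemma~\ref{lem:ece}, with $q=Q$ and $\delta=\sigma$, once for each of the $\nu^2$ block entries. It gives $F^{\otimes L}g$ in $O(Q^L\nu^2)$ operations.

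The whole product thus costs $O(N_L^2)$. For a general large $N$, take the largest $L$ with $N_L\le N$. Then
\[
N^\alpha<N_{L+1}^\alpha\le\big(2M^{(1+2^{18}\sigma)(L+1)}\big)^\alpha\le M^{\alpha_1L}\le K^L.
\]
Pad the inner dimension and cover the output by at most $4N^2/N_L^2$ tiles of side $N_L$.
\end{proof}

\section{Results}

\subsection{Cost of the Merge Step}\label{sec:merge}

We obtain seeds from two known results.

\begin{fact}[Uzna\'nski \cite{Uznanski}; see also \cite{ABZ}]\label{f:dual}
For all $0<\alpha_1<1/2$ and $\eta>0$, and all sufficiently large $M$, complex $M\times\lceil M^{\alpha_1}\rceil$ by $\lceil M^{\alpha_1}\rceil\times M$ multiplication has a bilinear algorithm with at most $M^{2+\eta}$ products.
\end{fact}

\begin{fact}[Ye {\cite[Theorem 14.5]{Ye}}]\label{f:ye}
There is an absolute constant $C>0$ with the following property. For every integer $\tau\ge1$, a Kronecker product of any $j$ complex square matrices of order $q\ge2$ is a product of $\tau$ possibly rectangular matrices with at most $(\tau q)^C(q^j)^{1+C/\tau^2}$ nonzero entries in total.
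\end{fact}

\begin{theorem}\label{thm:mm}
Fix $0<\alpha<1/2$. If $K\le\min(N_1,N_2)^\alpha$, a complex $N_1\times K$ matrix can be multiplied by a $K\times N_2$ matrix with $O(N_1N_2)$ operations in total. The constant depends only on $\alpha$.
\end{theorem}

\begin{proof}
By tiling, we may assume $N_1=N_2$. By Proposition~\ref{prop:amp}, it suffices to construct an $(\alpha_1,\sigma)$-seed for all $0<\alpha_1<1/2$ and $0<\sigma<1$. Choose an integer $\tau\ge(C+3)/\sigma$, and put
\[
\gamma=\frac1{2\tau^2},\qquad\eta=\frac{\sigma\gamma}2.
\]
Take the algorithm of Fact~\ref{f:dual} at a large size $M_0$. Pad it with zero products until it has exactly $\beta M_0^2$ products, for an integer $1\le\beta\le M_0^{2\eta}$. Its decoder consists of $\beta$ square blocks placed side by side.

The $j$th tensor power has $Q=M_0^{2j}$ outputs and $R=\beta^jQ\le Q^{1+\eta}$ products. After its columns are reordered, its decoder consists of $\beta^j\le Q^\eta$ square blocks. Each block is a Kronecker product of $j$ matrices of order $M_0^2$. For large $j$, Fact~\ref{f:ye} writes each block as a product of $\tau$ matrices with at most $Q^{1+(C+1)/\tau^2}$ nonzero entries in total.

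We now pass from a shallow circuit to a sparse plus low-rank matrix, in the manner of Valiant \cite{Valiant}. In the $\tau$ factors, set to zero every row with more than $Q^{(C+2)/\tau^2}$ nonzero entries. There are at most $Q^{1-1/\tau^2}$ such rows, and each deletion changes the product by a matrix of rank at most one. The product of the modified factors has at most $Q^{(C+2)/\tau}$ nonzero entries per row.

Place these modified products side by side to form $D_0$, and let $D_1=D-D_0$. Each row of $D_0$ has at most $Q^{\eta+(C+2)/\tau}\le Q^\sigma$ nonzero entries. Also $\operatorname{rank}D_1\le Q^{\eta+1-1/\tau^2}\le Q^{1-\gamma}$. With $r=\lfloor Q^{1-\gamma}\rfloor$,
\[
r^\sigma R^{1-\sigma}\le Q^{1-\sigma\gamma+\eta}=Q^{1-\sigma\gamma/2}.
\]
Conditions (S1)--(S3) therefore hold once $j$ is large enough.
\end{proof}

The bound matches the size of the output. For $\alpha>1/2$, Vassilevska Williams has shown that even $N^{2+o(1)}$ is impossible \cite{VW}. Only the endpoint $\alpha=1/2$ is left open.

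\paragraph{Working memory.}
Let $N=\min(N_1,N_2)$ and choose $\alpha<\alpha'<1/2$. Apply the theorem with exponent $\alpha'$ to one tile of side $\lceil N^{\alpha/\alpha'}\rceil$ at a time. The order of the operation count is unchanged, and the working memory is $O(N^{2\alpha/\alpha'})=o(N^2)$.

\paragraph{Addressing and setup.}
The bound also holds for expected time on a random-access machine with unit-cost complex arithmetic and logarithmic-size addresses. The program for side $M$ and exponent $\alpha'$ can be generated in expected time $M^{O(1)}$. Indeed, the seed is fixed, the sets \eqref{eq:sets} are found greedily, and the maps $h(y)$ are found by Gaussian elimination. The random choice in Lemma~\ref{lem:code} succeeds with probability above $1/2$, and it is verified by checking at most $2^k=M^{O(1)}$ sets $T$.

Take $M=\lceil N^{1/j}\rceil$, with a constant $j$ large enough that this setup costs $O(N)$. Run the $j$th tensor power by replaying each of the three stored linear maps along one axis at a time. This takes $O(M^{2j})=O(N^2)$ steps, addressing included. For large $N$ it accommodates inner dimension $\lfloor M^{\alpha'}\rfloor^j\ge N^\alpha$.

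\subsection{Scalability Analysis}

\begin{theorem}\label{thm:sim}
Fix $0<\epsilon<1/4$. Let a circuit with $G$ gates act on $|0\cdots0\rangle$, and distribute its output over $2^m$ processes with $l=n-m$ local qubits. Suppose that some cut has at least $\lfloor l/2\rfloor$ local qubits on each side, and that
\[
c\le(1/4-\epsilon)l,\qquad G\,2^m\le2^{l/4}.
\]
Then each process can compute its $2^l$ amplitudes exactly with $O(2^l)$ operations and memory for $(1+o(1))2^l$ complex numbers. It receives no data other than the circuit and the cut. The total work is $O(2^n)$, with a constant that depends only on $\epsilon$.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg}. Each side has at most $m+\lceil l/2\rceil$ qubits. The factors $X$ and $Y$ therefore cost
\[
O(G2^{c+m+l/2})=O(2^{(1-\epsilon)l})
\]
operations, and the same bound covers their storage. Both sides of the local block are at least $2^{\lfloor l/2\rfloor}$. For large $l$ we have $c\le(1/2-\epsilon)\lfloor l/2\rfloor$. Theorem~\ref{thm:mm} and its memory bound now apply with $\alpha=1/2-\epsilon$.
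\end{proof}

For circuits of polynomial size and large $n$, the condition on $G$ permits every $m\le n/6$. On a chain of qubits, the usual layout with the top $m$ qubits global \cite{ZFL} is covered by cutting in the middle of the local qubits.

\subsection{Ablation of the Cited Results}

Facts~\ref{f:dual} and~\ref{f:ye} serve only to supply seeds. The following construction uses neither. Together with Proposition~\ref{prop:amp}, it proves Theorem~\ref{thm:mm} for $\alpha\le0.09$ and Theorem~\ref{thm:sim} for $c\le0.045\,l$.

\begin{proposition}
A $(0.0904,\sigma)$-seed exists for every $0<\sigma<1$.
\end{proposition}

\begin{proof}
Let $p$ be a large prime, and put $h=\lceil10\log_2p\rceil$, $M=p2^h\le2p^{11}$ and $K=\lfloor p^{0.995}\rfloor$. Then $M^{0.0904}\le K\le M$. Divide the output into tiles $Z_w=\sum_{j=1}^K\Theta_{w,j}$ of side $2^h$, indexed by $w\in\mathbb F_p^2$.

For each $w$, form $S_w\subseteq[2h]$ by choosing one element of every pair $\{2i-1,2i\}$ independently and uniformly. For $w\ne w'$, the mean of $2^{-|S_{w'}\setminus S_w|}$ is $(3/4)^h\le p^{-4.15}$. We can therefore fix the sets so that
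\[
\sum_{w\ne w'}2^{-|S_{w'}\setminus S_w|}\le p^{-0.15}.
\]
Regard tile $w$ as a function on $\{0,1\}^{2h}$ with row coordinates $S_w$. Identity \eqref{eq:agg} computes an aggregate for these sets with $4^h$ main products, one per entry, and at most $p^{-0.15}4^h$ cross products.

For a line $\lambda\subset\mathbb F_p^2$ of slope $j\in[K]$, let $P_\lambda=\sum_{w\in\lambda}\Theta_{w,j}$. These are $Kp$ aggregates. Two distinct points lie on at most one such line, so
\[
Z_{w'}=\sum_{\lambda\ni w'}P_\lambda-E_{w'},
\]
where each $E_{w'}$ is again an aggregate.

The main products of the $E_{w'}$ number exactly $Q=p^24^h$, and each output uses one of them. Let $D_0$ retain these columns of the decoder, and let $D_1$ retain the others. The number of other columns is at most
\[
p^{-0.15}Q+2Kp\,4^h\le3p^{-0.005}Q.
\]
Thus $Q\le R\le2Q$ for large $p$, and we may take $r=\lceil3p^{-0.005}Q\rceil$. Since $r/Q\to0$, conditions (S1)--(S3) hold for all sufficiently large $p$.
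\end{proof}

\subsection{Comparison on Standard Circuit Families}

We apply Theorem~\ref{thm:sim} to the three types of circuit benchmarked in \cite{ZFL}, taking $m=0$ for simplicity.

\paragraph{HEA.}
Let each layer consist of arbitrary single-qubit rotations and staggered CNOT gates, one on each bond of a chain. Then $c=d$. Up to $(1/4-\epsilon)n$ layers cost $O(2^n)$ operations in total. At linear depth, this saves a factor of $\Theta(n^2)$ over gate-by-gate simulation with bounded fusion, and $\Theta(n^{3/2})$ over the layer-by-layer bound in Table~\ref{tab}.

\paragraph{QAOA.}
With $p$ rounds on a graph that has $b$ edges across a bisection, we have $c\le pb$. On a square grid of even side, $b=\sqrt n$. Hence $(1/4-\epsilon)\sqrt n$ rounds cost $O(2^n)$ operations.

\paragraph{QFT.}
Consider a product input and the approximate transform that keeps only the controlled phases between qubits at distance at most $b$ \cite{Cop94}. There are at most $n$ omitted gates at each distance $k>b$, and each is within $\pi2^{-k}$ of the identity. The operator error is therefore at most $\pi n2^{-b}$. The phases that cross the middle commute with the later gates of the first half, so they can be collected into one block. This block is controlled by $b$ qubits of the second half, which gives $c\le b$. The final bit reversal only relabels the output. Taking $b=\lfloor(1/4-\epsilon)n\rfloor$ gives exponentially small error in $O(2^n)$ operations.

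\medskip
The restriction on the initial state is necessary for linear algorithms. A layer of Hadamard gates has cut cost zero, yet applying it to an arbitrary vector takes $\Omega(2^n\sqrt n)$ linear operations \cite[Theorem 1.1]{OpenAI}.

\section{Conclusion}

We have shown that thin matrix products can be computed in time linear in their output for every exponent below $1/2$. As a consequence, polynomial-size circuits with cut cost up to $(1/4-\epsilon)n$ need only a constant number of operations per amplitude. In the distributed setting the same holds with $n$ replaced by the number of local qubits, and no amplitudes are communicated.

The constants in our construction are very large, and we claim no speedup at the 20 to 30 qubits of current benchmarks. The analysis assumes exact arithmetic, and Theorem~\ref{thm:sim} does not cover circuits whose balanced cuts all have high cost. Natural next steps are to find small seeds, to study rounding errors, and to settle the endpoint $\alpha=1/2$.

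\end{document}
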